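\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\def\CC{{\mathbb C}}
\def\DD{{\mathbb D}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\cA{{\mathcal A}}
\def\cE{{\mathcal E}}
\def\cJ{{\mathcal J}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\newcommand{\BOX}{\rule{2mm}{2mm}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\av}[2]{\langle #1\rangle_{#2}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{definition}[lemma]{DEFINITION}
\numberwithin{equation}{section}

\begin{document}

\title[Curve fibrations over a simple abelian variety]{Hyperbolicity of varieties of general type fibred in curves over a simple abelian variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective manifold of general type and of dimension $n$, fibred over a simple abelian variety of dimension $n-1$. We show that $X$ is Kobayashi hyperbolic and algebraically hyperbolic modulo a proper subvariety. Thus the strong Green--Griffiths--Lang conjecture holds for $X$. As a consequence, a projective manifold with $q\ge \dim -1$ and simple Albanese variety is special if it admits a Zariski dense entire curve.
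\end{abstract}

\maketitle

\section{Introduction and the statement of the main result}

Campana \cite{Ca} has conjectured that only special varieties carry Zariski dense entire curves. For varieties of general type this is the conjecture of Green and Griffiths, which Lang \cite{La} strengthened by asking for hyperbolicity outside a proper subvariety. When the irregularity $q(X)$ is at least $\dim X$, Campana's conjecture was proved by Lu and Winkelmann \cite{LW}, building on the theorem of Bloch and Ochiai and on the work of Noguchi, Winkelmann and Yamanoi \cite{NWY1,NWY2}. Here we go one step below that range, to varieties whose Albanese map is a fibration in curves.

A fibration is a surjective morphism with connected fibers. A projective manifold $X$ is special if no invertible subsheaf of $\Omega^p_X$, $p>0$, has Kodaira dimension $p$. An abelian variety is simple if it has no proper nonzero abelian subvariety.

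\begin{definition}
Let $X$ be a projective manifold with a K\"ahler form $\omega$ and let $E\subset X$ be Zariski closed. We call $X$ {\bf\em Kobayashi hyperbolic modulo $E$} if, for each compact subset of $X\setminus E$, the derivatives $f'(0)$ of the holomorphic discs $f:\DD\to X$ centered in that subset are bounded. We call $X$ {\bf\em algebraically hyperbolic modulo $E$} if there is a constant $C>0$ such that
$$\int_S f^*\omega\le C\,(2g(S)-2)$$
for every compact Riemann surface $S$ and every nonconstant holomorphic map $f:S\to X$ with $f(S)\not\subset E$.
\end{definition}

Our main theorem is the following.

\begin{theorem}\label{main}
Let $X$ be a complex projective manifold of general type and of dimension $n\geq2$ which admits a fibration onto a simple abelian variety of dimension $n-1$. Then there is a proper Zariski closed subset $E$ such that $X$ is Kobayashi hyperbolic and algebraically hyperbolic modulo $E$. In particular, $E$ contains every nonconstant entire curve.
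\end{theorem}

\begin{cor}\label{cor}
Let $X$ be a complex projective manifold with $q(X)\geq\dim X-1$ and simple Albanese variety. If $X$ admits a Zariski dense entire curve, then $X$ is special.
\end{cor}

Nothing is assumed about the singular fibers, the variation in moduli or the Chern numbers. For instance, if $L$ is ample on a simple abelian variety $A$, the theorem applies to every smooth hypersurface of class $L\boxtimes\cO(d)$, $d\geq4$, in $A\times\PP^2$. For $n=2$ simplicity is automatic.

The closest earlier results concern varieties of maximal Albanese dimension. Besides those above, see \cite{CDY,Ya2} for the degeneracy of entire curves and for algebraic hyperbolicity, and \cite{Ya3} for the Kobayashi hyperbolicity of subvarieties of abelian varieties modulo their special set. For surfaces there are the theorems of Bogomolov and McQuillan \cite{Mc} under the condition $c_1^2>c_2$. For a family of curves, Yamanoi's height inequality \cite{Ya1} bounds the growth of an entire curve by that of its projection to the base, but does not give degeneracy.

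We do not settle the whole case $q(X)=\dim X-1$. We treat only projective $X$, and we need simplicity to know that every line in $A$ is Zariski dense. When $A$ is not simple, a curve can follow cosets along which the fibration degenerates, and our argument does not cover this.

The proof runs as follows. Rescaling a large disc at a typical point produces a section of $X$ over a line in $A$. We show that recurrent sections of this kind are algebraically degenerate. Degenerate sections are isolated because their normal bundle is negative, so all sections lie in finitely many divisors. Jensen's formula then bounds the disc.

Several ideas are borrowed. The height estimate uses the construction of Kodaira and Parshin, and the negativity is Arakelov's. The count of jet differentials in lemma~\ref{jets} adapts Demailly's probabilistic estimate \cite{De}, in an algebraic form close to Cadorel's \cite{Cad}. Lemma~\ref{flux} is in the spirit of the index formula of Camacho and Sad as used by McQuillan and Brunella \cite{Mc,Br}. Meromorphic functions with compact families of translates go back to Yosida, see \cite{MT}.

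\section{Preliminaries on curve fibrations}

Let $a:X\to A$ be as in theorem~\ref{main}. Its general fiber has genus at least two. The conclusions of the theorem are unaffected by a birational modification of $X$ and by base change under an isogeny $A_1\to A$. We take for $\omega$ the Fubini--Study form of an embedding of $X$, and we put $\omega_A=dd^c|x|^2$ in linear coordinates on $A$. The normalization is $dd^c\log|z|^2=\delta_0$, and area on $\CC$ means $dA=dd^c|z|^2$. The letter $C$ denotes constants that may change from line to line.

Fix a smooth function $\chi\geq0$ supported in the unit disc, with $\chi(0)>0$ and $\int\chi\,dA=1$. For a measure $\nu$ on $\CC$ put
$$\av{\nu}{R}=R^{-2}\int\chi(w/R)\,d\nu(w).$$
Integration by parts gives
\begin{equation}\label{parts}
\av{dd^cU}{R}=O(R^{-2})
\end{equation}
whenever the integrals of $|U|$ over the unit discs meeting $D(0,R)$ are bounded independently of $R$. We will often use the next fact.

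\begin{lemma}\label{sub}
Let $U\le0$ on $D(0,4R)$ satisfy $dd^cU\geq-\nu$, where $\nu\geq0$ has mass at most $B$. Suppose that $U\geq-t$ on a subset of $D(0,R)$ of area at least $1/B$. Then $\int_{D(0,3R)}|U|\,dA$ and the total variation of $dd^cU$ on $D(0,2R)$ are at most $C(R,B)(1+t)$.
\end{lemma}

\pf The logarithmic potential of $\nu$ is bounded above and bounded in $L^1$. Adding it to $U$ gives a subharmonic function which is at most $C$ everywhere and at least $-t-C$ somewhere in $D(0,R)$. Now apply the Poisson--Jensen formula. \BOX\\

We choose $X$ to be the minimal regular model of its generic fiber over the generic point of each divisor of $A$. Let $\Delta\subset A$ be a reduced ample divisor such that $a$ is smooth over $A\setminus\Delta$, and let $s_\Delta$ be its defining section, with $\|s_\Delta\|\le1$. By generic smoothness, applied to a stratification of $a^{-1}(\Delta)$, there is a Zariski closed $\Sigma\subset\Delta$ of codimension at least two in $A$, containing the singular locus of $\Delta$, such that over $\Delta\setminus\Sigma$:
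\begin{itemize}
\item[(M1)] the fibers are curves, and $K_X$ has nonnegative degree on their components;
\item[(M2)] the image of $da$ at every point contains the tangent space of $\Delta$;
\item[(M3)] the components of the fibers vary locally in analytic families of cycles.
\end{itemize}
We may enlarge $\Sigma$ when needed. By (M1) and (M2), the pull-back of $X$ to a curve which avoids $\Sigma$ and is transversal to $\Delta$ is a smooth, relatively minimal surface.

A {\em line} is a map $\ell(w)=x+wv$ from $\CC$ to $A$ with $|v|=1$. The lines form a compact space on which $\CC$ acts by translating $w$. Since $A$ is simple, every line is Zariski dense. We call $w$ a {\em bad point} of $\ell$ if $\ell(w)\in\Sigma$ or if $\ell$ is tangent to $\Delta$ at $w$.

\begin{lemma}\label{lines}
The following hold uniformly in the line $\ell$.
\begin{itemize}
\item[(i)] Let $p_1,\dots,p_r$ be sections, not all zero, of a hermitian line bundle on $A$. Then $\log\sum\|p_i\circ\ell\|^2$ has bounded $L^1$ norm on unit discs, and each unit disc contains a disc of fixed radius on which it is bounded below. The common zeros of the $p_i\circ\ell$ in a unit disc have bounded total multiplicity.
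\item[(ii)] The number of bad points in $D(0,R)$ is $o(R^2)$.
\end{itemize}
\end{lemma}

\pf No line lies in the common zero set of the $p_i$, so (i) follows from compactness and lemma~\ref{sub}.

For (ii), let $b(\ell)$ be the sum of $\chi(w)\,{\rm ord}_w\ell^*\Delta$ over the bad points. This function is bounded and upper semicontinuous. If (ii) fails, a limit of averages over large discs is an invariant probability measure on the space of lines with $\int b>0$. By the ergodic theorem some line $\ell$, of direction $v$, has bad points of positive density. No component of $\Delta$ is invariant under $v$, so these points are mapped into an algebraic set of codimension at least two. But by \cite{NWY1} (see \cite[Theorem 4.3]{LW}), the counting function of a Zariski dense entire curve in $A$ with respect to such a set is at most $\epsilon$ times the order function, for every $\epsilon>0$ and for radii outside a set of finite measure. The order function of $\ell$ is $O(r^2)$, a contradiction. \BOX\\

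The next lemma is a local form of the height inequality for families of curves.

\begin{lemma}\label{height}
There are constants $M,C$ with the following property. Let $f:S\to X$ be a holomorphic map from a Riemann surface and put $h=a\circ f$. Assume that $h(S)\not\subset\Delta$ and that $S\setminus h^{-1}(\Delta)$ is hyperbolic, with Poincar\'e metric $\lambda|dz|$. Then there is a singular conformal metric $e^{\psi/M}|dz|^2$ on $S$ such that, in the coordinate $z$ of any disc immersed in $S$,
\begin{itemize}
\item[(a)] $dd^c\psi\geq f^*\omega-C\,h^*\omega_A$ as currents;
\item[(b)] $\psi(z)\le C+2M\log\big(\rho^{-1}+\sup_{D(z,\rho)}|h'|\big)$ when $D(z,\rho)$ lies in the disc;
\item[(c)] $\psi(z)\geq M\log(\lambda^2+|h'|^2)-C_\epsilon$ when $\|s_\Delta(h(z))\|\geq\epsilon$.
\end{itemize}
\end{lemma}

\pf Put $X^\circ=X\setminus a^{-1}(\Delta)$. The construction of Kodaira and Parshin \cite{Pa,MD} gives a finite \'etale cover of $X^\circ$ and a smooth family of curves on it, whose member over $x$ is a cover of the fiber through $x$ branched exactly at $x$. By the theorems of Torelli and de Franchis, the period map is not constant along the fibers of $a$. Add a level structure, embed the Baily--Borel compactification in a projective space, and take the symmetric product over the sheets. This gives a morphism $\mu:X^\circ\to\PP^N$ which is nonconstant on the fibers of $a$. By Borel's theorem \cite{Bo}, the invariant metric of the Siegel modular variety dominates the metric induced from the projective space. Hence the Schwarz lemma gives
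$$f^*\mu^*\omega_{FS}\le C\lambda^2dA\quad\text{on } S\setminus h^{-1}(\Delta).$$

Since $A\setminus\Delta$ is affine, $\mu^*\cO(1)$ is ample on $X^\circ$. So for some $m$, finitely many algebraic sections $\sigma_i$ generate $\mu^*\cO(m)\otimes\cO_X(-1)$ on $X^\circ$. The function $\varphi=\log\sum\|\sigma_i\|^2$ satisfies $dd^c\varphi\geq\omega-m\mu^*\omega_{FS}$, and $\varphi+N'\log\|s_\Delta\|^2$ is bounded above for some $N'$. Put
$$\psi=\varphi\circ f+N'\log\|s_\Delta\circ h\|^2+M\log\big(\|s_\Delta\circ h\|^2(\lambda^2+|h'|^2)\big).$$
Then (c) is clear. For (b), let $d$ be the smaller of $\rho$ and the distance from $z$ to $h^{-1}(\Delta)$. We have $\lambda(z)\le C/d$, and $\|s_\Delta(h(z))\|\le Cd\sup|h'|$ if $d<\rho$. This gives (b).

Normalize $\lambda$ by $dd^c\log\lambda^2=\lambda^2dA$. As $\log|h'|^2$ is subharmonic,
$$dd^c\log(\lambda^2+|h'|^2)\geq\frac{\lambda^4}{\lambda^2+|h'|^2}\,dA\geq(\lambda^2-|h'|^2)\,dA.$$
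So (a) holds off $h^{-1}(\Delta)$ for large $M$. It holds across these points because $\psi$ is locally bounded above. \BOX

\begin{definition}
A {\bf\em straight section} is a holomorphic map $s:\CC\to X$ such that $a\circ s$ is a line. A sequence of holomorphic maps $g_k$ to $X$, defined on discs that exhaust $\CC$, is {\bf\em straightening} if $a\circ g_k$ converges locally uniformly to a line.
\end{definition}

We write $\psi_k$ for the function of lemma~\ref{height}, attached either to $g_k$ or to a map $S\to X$ of which $g_k$ is the pull-back to an immersed disc.

\begin{lemma}\label{compact}
Let $g_k$ be straightening, with limit line $\ell$. A subsequence converges to a straight section $s$, locally uniformly off $\ell^{-1}(\Delta)$. On each unit disc, the upper limits of $\int g_k^*\omega$ and $\int|\psi_k|\,dA$ are bounded by a constant independent of the disc and of the sequence. For each smooth $(1,1)$-form $\alpha$ on $X$, along the subsequence,
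$$\limsup_k\big|\av{g_k^*\alpha}{R}-\av{s^*\alpha}{R}\big|\le\epsilon_\alpha(R),$$
where $\epsilon_\alpha(R)$ is independent of the sequence and tends to $0$ as $R\to\infty$.
\end{lemma}

\pf The bounds follow from lemmas~\ref{height}, \ref{lines}(i) and~\ref{sub}. Over a small ball in $A\setminus\Delta$ the space $X$ is complete hyperbolic, so a subsequence converges off $\ell^{-1}(\Delta)$. The limit has locally finite area and therefore extends to $\CC$. By Bishop's theorem we may assume that the graphs of the $g_k$ converge, as cycles, to the graph of $s$ plus effective cycles in the fibers over the points of $\ell^{-1}(\Delta)$. These cycles have bounded area. By lemma~\ref{lines}(ii), it remains to show that the cycle $V$ over a point $w_0$ which is not bad is zero.

Let $D$ be a small closed disc around $w_0$. The pull-backs $Y_k$ of $X$ to $D$ by $a\circ g_k$ are smooth surfaces. They converge to the pull-back $Y$ by $\ell$, and we identify them with $Y$ by diffeomorphisms tending to the identity. For large $k$, the class of $g_k$ relative to the boundary is then $s+V$. By (M3), each component of the singular fiber of $Y$ is homologous to a vertical curve in $Y_k$. Hence
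$$(s+V)\cdot V\geq0.$$
The normal bundle of a section is the restriction of $K_X^{-1}$. Fix a nonvanishing normal vector field along the boundary of $s$, and nearby ones along the boundaries of the $g_k$. The relative Euler number of the normal bundle is both a self-intersection number and a relative Chern number of $K_X^{-1}$. Subtracting these identities for $g_k$ and for $s$ gives
$$2\,s\cdot V+V^2=-K_X\cdot V.$$
Therefore $s\cdot V+K_X\cdot V\le0$. Both terms are nonnegative by (M1), so $s\cdot V=0$ and $V^2\geq0$. By Zariski's lemma $V$ is a multiple of the fiber, and $s\cdot V=0$ forces $V=0$. \BOX

\section{Degeneracy of recurrent sections}

By lemma~\ref{compact}, the straight sections form a compact metrizable space for local convergence in measure, and $\CC$ acts on it by translations. We call a section {\em recurrent} if it lies in a minimal nonempty closed invariant subset. By Zorn's lemma, every straight section has a recurrent one among the limits of its translates. This section is devoted to the following result.

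\begin{prop}\label{rec}
A recurrent straight section is not Zariski dense.
\end{prop}

Suppose that $s$ is recurrent and Zariski dense. We regard $\CC(X)$ as a field of meromorphic functions on $\CC$ through $s$, and we let $K$ be the field generated by these functions and all their derivatives. A divisor on $\CC$ is {\em bounded} if the sums of the absolute values of its coefficients over unit discs are bounded.

\begin{lemma}\label{tame}
Every nonzero $u\in K$ has a bounded divisor. For each $\delta>0$, $u$ is bounded on the set of points at distance at least $\delta$ from its poles.
\end{lemma}

\pf Let $(x_0:\dots:x_r)$ be the homogeneous coordinates on $X$, with $x_0\neq0$. A differential polynomial in the $x_i/x_0$ that vanishes along a section vanishes along all limits of its translates. By minimality, the same differential polynomials vanish along $s$ and along any limit $s_\infty$ of its translates. Write $u$ as a quotient of two differential polynomials and multiply both by a large power of $x_0$.

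Any sequence of translates $s_k$ has bounded area on $D(0,4)$. Choose there holomorphic lifts $G_k$ to $\CC^{r+1}$ such that $\log|G_k|^2$ is the logarithmic potential of $s_k^*\omega|_{D(0,4)}$. A subsequence converges locally uniformly to a lift $G\not\equiv0$ of some $s_\infty$. Along it, the translates of $u$ are quotients $P_k/Q_k$ of holomorphic functions with $P_k\to P\not\equiv0$ and $Q_k\to Q\not\equiv0$. Hurwitz's theorem gives the first assertion. The second follows from the maximum principle on a circle of radius less than $\delta$ that avoids the zeros of $Q$. \BOX\\

Fix a free ultrafilter on $\NN$. The degree of a bounded divisor $b$ is the limit of $R^{-2}\sum_{|w|<R}b(w)$ along it.

Let $\theta\in K$, and let $P$ be the support of a bounded divisor containing the poles of $\theta$. For small $\delta$, each connected component of the union of the discs $D(w,\delta)$, $w\in P$, consists of a bounded number of discs. We call the set of their centers a {\em cluster}. Integrate $\theta$ over the boundary of a component, or over the boundary of the union of $D(0,R)$ with the components meeting its closure. Lemma~\ref{tame} gives:
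\begin{itemize}
\item[(R)] The sum of the residues of $\theta$ over one cluster is bounded. Its sum over the clusters whose components meet $\overline{D(0,R)}$ is $O(R)$.
\end{itemize}
Taking $\theta=u'/u$, we see that the divisor of any $u\in K^*$ has degree zero.

A {\em model} is a projective manifold $Z$ with an inclusion $\CC(Z)\subset K$. It carries a Zariski dense entire curve $s_Z$. Pulling back divisors defines an additive degree on ${\rm Pic}(Z)$, which is nonnegative on effective divisors. By lemma~\ref{lines}(i) and (\ref{parts}), $\deg a^*\Delta>0$. Since $K_X$ is big,
\begin{equation}\label{pos}
\deg K_X>0.
\end{equation}

A {\em lattice} $\cL$ in a finite dimensional $K$-vector space $V$ assigns to each $w\in\CC$ a free $\cO_w$-module $\cL_w$ of maximal rank in $V\otimes_K{\rm Frac}(\cO_w)$. We require that it lie between the twists by $\pm b$ of the module spanned by a basis of $V$, for some bounded divisor $b$. Its degree is that of the divisor of a generator of $\det V$, viewed as a meromorphic section of $\det\cL$. Subspaces and quotients inherit lattices, and the degree is additive. It is monotone for inclusions of lattices in the same space. A lattice of rank one has nonnegative degree if some nonzero element of $V$ lies in every $\cL_w$. A vector bundle on a model defines a lattice whose degree is that of its determinant.

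On $\Omega=\Omega_{K/\CC}$ we have the connection $\nabla(f\,du)=f'du+f\,du'$. For a model $Z$, let $\cL_j(Z)$ be the lattice spanned at $w$ by the $du^{(i)}$, where $i\le j$ and $u$ is regular at $s_Z(w)$. Thus $\cL_0=s_Z^*\Omega_Z$ and $\cL_{j+1}=\cL_j+\nabla\cL_j$. Put
$$d_j(Z)=\deg\cL_j(Z)-\deg\cL_{j-1}(Z).$$

\begin{lemma}\label{jets}
Let $Z$ be a model and let $g_1,\dots,g_N$ be a transcendence basis of $F=\CC(Z)$. Suppose that $g_i'\in F$ for $i\le q$, and that the $g_i^{(j)}$ with $i>q$ and $j\geq1$ are algebraically independent over $F$. Then $d_j(Z)$ is nonincreasing in $j$, and its limit is at most $0$.
\end{lemma}

\pf We construct a jet differential with a controlled leading term along the jets of $s_Z$, and then compute the degree of that term.

{\em Step 1: coordinates.} Let $J^kZ$ be the bundle of $k$-jets of parametrized curves and let $D$ be the total derivative. Put $c_i=g_i'$ for $i\le q$ and $c_i=0$ for $i>q$. The functions
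$$u_{ij}=D^{j-1}(Dg_i-c_i),\qquad 1\le i\le N,\quad 1\le j\le k,$$
are coordinates on the generic fiber of $J^kZ\to Z$. On this fiber, the Zariski closure $Z_k$ of the $k$-jet of $s_Z$ is defined by $u_{ij}=0$ for $i\le q$.

Let $\cE_m$ be the vector bundle on $Z$ of polynomial functions on jets of weight at most $m$. Its generic fiber has as basis the monomials $u^l$ with $\sum jl_{ij}\le m$. Put $l_i=\sum_jl_{ij}$. Choose a modification $\sigma:Z'\to Z$ on which the spans of $dg_1,\dots,dg_i$ extend to a flag of subbundles of $\sigma^*\Omega_Z$, with successive quotients $L_i$. Order the variables lexicographically by $(j,i)$, and order the monomials lexicographically, starting from the largest variable. A change of coordinates acts on the $j$-th derivatives linearly, up to a polynomial in lower derivatives. Hence this order filters $\sigma^*\cE_m$ by subbundles with successive quotients $\sum_il_iL_i$.

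Fix a very ample $H$ on $Z'$ and a rational $\eta>0$. For a large and divisible integer $\lambda$ put
$$G=\lambda(\eta H-\sigma^*K_Z),\qquad G_l=G+\sum l_iL_i=\lambda\eta H+\sum(l_i-\lambda)L_i.$$
For $0<\delta<\eta$, call $l$ {\em typical} if $|l_i-\lambda|\le\delta\lambda$ for all $i$. Call it {\em low} if $l_i<(1-\delta)\lambda$ for some $i\le q$, and {\em high} if $\sum_{i\le q}l_i>q(1+\delta)\lambda$. We fix $\delta$ so small that $G_l-\frac12\lambda\eta H$ is ample for typical $l$. For such $l$ and large $\lambda$ we then have $h^1(G_l)=0$ and $h^0(G_l)\geq c\lambda^N$ with $c>0$. For all $l$ we have $h^1(G_l)\le C(\lambda+\sum l_i)^N$. These constants do not depend on $k$.

{\em Step 2: for large $k$ and suitable $\lambda,m$, some section $Q$ of $\sigma^*\cE_m\otimes G$ has no low monomial and has a monomial which is not high.}

The space of all sections has dimension at least $\sum_l(h^0-h^1)(G_l)$. Taking leading coefficients shows that the sections having only high monomials form a space of dimension at most $\sum_{l\ \rm high}h^0(G_l)$.

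Next, we have
$$D=\sum_i(u_{i1}+c_i)\frac{\partial}{\partial g_i}+\sum_{i,j}u_{i,j+1}\frac{\partial}{\partial u_{ij}}.$$
Let $B$ be an effective divisor on $Z$ that bounds the poles of the vector fields $\partial/\partial g_i$ and $\sum c_i\partial/\partial g_i$. Each application of $D$ adds at most $2B$ to the poles of the coefficients. So the coefficient of $u^l$ in a section lies in $H^0(G+2m\sigma^*B)$. Its vanishing imposes at most $C(\lambda+m)^N$ conditions, with $C$ independent of $k$. It therefore suffices to find $m$ with
\begin{equation}\label{count}
\sum_l\Big(h^0(G_l)1_{\rm typical}-h^1(G_l)-C(\lambda+m)^N1_{\rm low}\Big)>0,
\end{equation}
the sum being over the monomials of weight at most $m$.

Multiply the left side by $e^{-tm}$, where $t=(\log k)/\lambda$, and sum over $m$. Up to a positive factor, the result is an expectation in which the $l_{ij}$ and $l_0=m-\sum jl_{ij}$ are independent geometric random variables. As $\lambda\to\infty$, the variables $tjl_{ij}$ and $tl_0$ converge in law, with all their moments, to independent standard exponentials $X_{ij}$ and $X_0$. So $l_i/\lambda$ converges to
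$$Y_i=\frac1{\log k}\sum_{j\le k}\frac{X_{ij}}j,$$
and $m/\lambda$ converges to a variable whose $L^{2N}$ norm is $O(k)$. The sum $\sum_jX_{ij}/j$ has the law of the maximum of $k$ independent standard exponentials, with distribution function $(1-e^{-y})^k$. Hence $Y_i\to1$ in every $L^p$, $p<\infty$, as $k\to\infty$, and
$$\Pr(Y_i<1-\delta)\le\exp(-k^\delta).$$
By the Cauchy--Schwarz inequality, the lower limit as $\lambda\to\infty$ of our expectation divided by $\lambda^N$ is at least
$$c\Pr({\rm typical})-C\Pr({\rm not\ typical})^{1/2}-Ck^N\exp(-k^\delta/2).$$
This is positive for large $k$, which gives (\ref{count}).

{\em Step 3: degrees.} Let $\cJ_j$ be the lattice obtained by pulling back $\Omega_{J^jZ}$ by the jet of $s_Z$. It surjects onto $\cL_j$. The kernel $\cN_j$ is a lattice in the span of the $du_{ij'}$ with $i\le q$ and $j'\le j$. We have $\cJ_j/\cJ_{j-1}=s_Z^*\Omega_Z$, and the image $\cS_j=\cN_j/\cN_{j-1}$ is a lattice in the span of $dg_1,\dots,dg_q$. Thus
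$$d_j=\deg K_Z-\deg\cS_j.$$
Differentiation sends $\cN_j$ into $\cN_{j+1}$ and induces the identity of $s_Z^*\Omega_Z$. So $\cS_j\subset\cS_{j+1}$, and $d_j$ is nonincreasing. Let $e_{ij}$ be the degree of the $i$-th graded piece of $\cS_j$ for our flag. For $j\le k$,
$$e_{i1}\le e_{ij}\le e_{ik}\le\deg L_i.$$

By Hartogs' theorem, $Q$ is a section on $Z$ of $\cE_m\otimes G_0$, where $G_0=\lambda(\eta\sigma_*H-K_Z)$. Let $\nu$ be its order at the generic point of $Z_k$. It has order at least $\nu$ at every point of $Z_k$. So its Taylor term of order $\nu$ is a regular section of ${\rm Sym}^\nu\cJ_k\otimes G_0$ along the curve. This term equals $\sum_{|\beta|=\nu}Q_\beta\,(du)^\beta$, where $Q_\beta$ is the coefficient of $u^\beta$ in $Q$ viewed as a polynomial in the $u_{ij}$ with $i\le q$. As $\cN_k$ is saturated, the term lies in ${\rm Sym}^\nu\cN_k\otimes G_0$. A nonzero $Q_\beta$ does not vanish along the curve, by the hypothesis of independence.

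Take the largest $\beta$ with $|\beta|=\nu$ and $Q_\beta\neq0$. It gives a nonzero regular section of a lattice of rank one and degree $\sum\beta_{ij}e_{ij}+\deg G_0$. With $\beta_i=\sum_j\beta_{ij}$ we obtain
$$0\le\sum_{i\le q}\beta_ie_{ik}+\lambda\big(\eta\deg\sigma_*H-\deg K_Z\big).$$
By step 2, $\beta_i\geq(1-\delta)\lambda$ and $\sum\beta_i\le q(1+\delta)\lambda$. Hence $|\beta_i-\lambda|\le2q\delta\lambda$. The $e_{ik}$ are bounded independently of $k$, so $d_k\le C\eta$ with $C$ independent of $\eta$ and $k$. Now let $\eta\to0$. \BOX

\begin{lemma}\label{flux}
If $K=\CC(Z)$ for a model $Z$, then $\deg\cL_i(Z)\le0$ for every $i$.
\end{lemma}

\pf The $\cL_j$ form an increasing sequence of lattices in the same space $\Omega$, so $d_j\geq0$. Lemma~\ref{jets} with $q=N$ gives $d_j\to0$. Let $e$ generate $\det\Omega$ and write $\nabla e=\theta e$ with $\theta\in K$. Let $b$ be the divisor of $e$ as a section of $\det\cL_i$.

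Fix $j\geq i$. Let $w$ be a point where $\cL_{j+1}=\cL_j$, so that $\cL_j$ is stable under $\nabla$ at $w$. Let $t$ be the local coordinate at $w$ and let $t^me$ generate $\det\cL_j$. Then $m\le-b(w)$ and $\theta+m/t$ is holomorphic. Hence
$${\rm Res}_w\,\theta=-m\geq b(w).$$
The remaining points form a bounded divisor of degree at most $d_{j+1}$.

Form clusters from the poles of $\theta$ and the support of $b$. On a cluster containing none of the remaining points, the sum of $b$ is at most the sum of the residues. By (R), on any other cluster the same holds for real parts, up to a constant independent of $j$. Summing over clusters and using (R) again gives $\deg b\le Cd_{j+1}$. Let $j\to\infty$. \BOX\\

\noindent{\bf Proof of proposition~\ref{rec}:}
Write $\cL_j=\cL_j(X)$, and let $\cA\subset\cL_0$ be spanned by the invariant $1$-forms of $A$. These are killed by $\nabla$, since $a\circ s$ is a line. By (M2), $a$ is a submersion at $s(w)$ whenever $w$ is not bad. By lemma~\ref{lines}(ii), the saturation of $\cA$ therefore has degree zero. So the torsion free quotient of $\cL_0/\cA$ has rank one and degree $\deg K_X$. The map $\nabla^j$ induces a surjection $\cL_0/\cA\to\cL_j/\cL_{j-1}$. It follows that $d_j(X)\geq0$ for all $j$, and that $d_j(X)\geq\deg K_X$ when $\cL_j$ has larger rank than $\cL_{j-1}$.

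The field $\CC(A)$ is stable under differentiation. Choose $y\in\CC(X)$ transcendental over it. If the derivatives $y',y'',\dots$ are algebraically independent over $\CC(X)$, the rank always increases. Lemma~\ref{jets}, with $Z=X$ and $q=n-1$, then contradicts (\ref{pos}).

Otherwise some $y^{(k)}$ is algebraic over $\CC(A)(y,\dots,y^{(k-1)})$. Then $\CC(X)(y',\dots,y^{(k)})$ is stable under differentiation, so it equals $K$. Take a model $Z$ of $K$ with a morphism to $X$. Both $\cL_k(X)$ and $\cL_k(Z)$ are lattices in $\Omega$, and lemma~\ref{flux} gives
$$0<\deg K_X\le\deg\cL_k(X)\le\deg\cL_k(Z)\le0.$$
This is again a contradiction. \BOX

\section{Structure of the space of straight sections}

We identify a rational section $W$ of $a$ with the closure of its image, which is a divisor. Put $u_W=\log\|\sigma_W\|^2\le0$, where $\sigma_W$ defines $W$. The smooth fibers contain no rational curves, so after enlarging $\Sigma$ we may assume that $W$ is a morphism on $A\setminus\Sigma$.

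\begin{lemma}\label{neg}
There are $c_W,R_W>0$ with the following property. If a straightening sequence $g_k$, with images not contained in $W$, converges to a straight section contained in $W$, then for all $R\geq R_W$,
$$\liminf_k\av{dd^c(u_W\circ g_k)}{R}\geq c_W.$$
\end{lemma}

\pf For a line bundle $L$ on $X$, let $L_W$ be the extension to $A$ of $W^*L|_{A\setminus\Sigma}$. By adjunction, $\cO(W)_W$ is dual to $(K_X)_W$. We first show that $(K_X)_W$ is ample.

Let $\Gamma$ be the normalization of a general translate of any curve in $A$. It avoids $\Sigma$ and is transversal to $\Delta$. The pull-back $Y\to\Gamma$ of $X$ is a relatively minimal surface, and $K_{Y/\Gamma}$ is the pull-back of $K_X$. This bundle is nef by Arakelov's theorem \cite{Ar,Be}, and it is big because the translate is general. The section $W_\Gamma$ induced by $W$ satisfies $W_\Gamma^2=-K_{Y/\Gamma}\cdot W_\Gamma$. If this number were zero, the Hodge index theorem would give $W_\Gamma^2<0$. So $(K_X)_W$ has positive degree on every curve, and on an abelian variety this implies ampleness.

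Next, let $L_W(v)$ be the value on $v$ of the invariant hermitian form representing $c_1(L_W)$. We claim that, uniformly in the line $\ell$ of direction $v$,
\begin{equation}\label{mean}
\av{(W\circ\ell)^*c_1(L)}{R}=L_W(v)+o(1)\qquad(R\to\infty).
\end{equation}
By (\ref{parts}) this is independent of the metric. By linearity we may take $L$ very ample, with a Fubini--Study metric. A basis of its sections gives sections $p_i$ of $L_W$ whose common zeros lie in $\Sigma$. We give $L_W$ a metric with invariant curvature. Then $(W\circ\ell)^*c_1(L)-\ell^*c_1(L_W)$ equals $dd^c\log\sum\|p_i\circ\ell\|^2$ minus the divisor of common zeros. So (\ref{mean}) follows from lemma~\ref{lines} and (\ref{parts}).

Finally, $dd^c(u_W\circ g_k)\geq-g_k^*c_1(\cO(W))$, and the limit of $g_k$ is $W\circ\ell$. Apply lemma~\ref{compact} and (\ref{mean}). \BOX

\begin{lemma}\label{iso}
With $R=R_W$, there is a constant $C$ such that every straight section $s$ not contained in $W$ satisfies $\av{(u_W\circ s)\,dA}{R}\geq-C$.
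\end{lemma}

\pf Let $\phi(w)\geq0$ be the negative of this average for the translate of $s$ by $w$. It is a smooth function. We have $dd^c(u_W\circ s)\geq-Cs^*\omega$, and $s$ has bounded area on unit discs. So lemma~\ref{sub} gives
\begin{equation}\label{grad}
|{\rm grad}\,\phi|\le C(1+\phi).
\end{equation}

There are constants $t,c>0$, independent of $s$, such that $\phi_{xx}+\phi_{yy}\le-c$ wherever $\phi\geq t$, where $w=x+iy$. Indeed, take a convergent sequence of sections with $\phi_k(0)\to\infty$. Its limit lies in $W$, since otherwise lemma~\ref{sub} would bound $\phi_k(0)$. Lemma~\ref{neg} then applies to it.

Suppose that $\phi(0)>t$. If $\phi>t$ on $D(0,\rho)$, the minimum principle gives
$$\phi(w)\geq t+\frac c4(\rho^2-|w|^2)\quad\text{on }D(0,\rho).$$
So there is a largest such $\rho$, and $\phi=t$ at some point of the circle $|w|=\rho$. At that point $|{\rm grad}\,\phi|\geq c\rho/2$. By (\ref{grad}), $\rho$ is bounded independently of $s$. Integrating (\ref{grad}) along a radius now bounds $\phi(0)$. \BOX

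\begin{prop}\label{finite}
After base change by an isogeny, there are finitely many rational sections $W_1,\dots,W_r$ whose union contains every straight section.
\end{prop}

\pf Let $s$ be a straight section which is not Zariski dense. Its closure $W$ dominates $A$, so it is a divisor. By \cite{NWY2}, a finite morphism to an abelian variety from a normal variety with a Zariski dense entire curve is \'etale. So the normalization of $A$ in $\CC(W)$ is an \'etale cover. After this base change, the preimage of $W$ is a union of rational sections.

If straight sections $s_k$ converge to $s$, then $s_k$ lies in $W$ for large $k$. To see this, lift the $s_k$ to the cover. Along a subsequence the lifts converge to a section lying in one rational section $W'$ above $W$. The averages of $u_{W'}$ along the lifts tend to $-\infty$, and lemma~\ref{iso} applies.

Every straight section has translates converging to a recurrent one, which is not Zariski dense by proposition~\ref{rec}. By the last paragraph, every straight section lies in a divisor $W$ as above, and the sections lying in a given $W$ form an open set. By compactness, finitely many $W$ suffice. \BOX\\

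We make this base change from now on and put
$$E=W_1\cup\dots\cup W_r\cup a^{-1}(\Delta),\qquad u=\sum u_{W_i}.$$
The list of the $W_i$ may be empty. Choose $B>0$ with $dd^cu\geq-B\omega$. For $f$ as in lemma~\ref{height}, with image not contained in $E$, put
$$U=u\circ f+B\psi,\qquad\nu=dd^cU+C_1h^*\omega_A.$$
By lemma~\ref{height}(a), we can fix $C_1$, independently of $f$, so that $\nu$ is a positive measure.

\begin{prop}\label{local}
There are $c,R_0>0$ such that, for every straightening sequence $g_k$ with images not contained in $E$ and every $R\geq R_0$,
$$\liminf_k\av{\nu_k}{R}\geq C_1+c.$$
\end{prop}

\pf We may assume that $g_k$ converges to a straight section $s$. It lies in exactly one $W_j$, because its line is Zariski dense. We have $\av{(a\circ g_k)^*\omega_A}{R}\to1$. By lemma~\ref{neg}, the term $u_{W_j}$ contributes at least $c_{W_j}$.

For $i\neq j$, apply lemma~\ref{iso} to the translates of $s$. Since $g_k\to s$ almost everywhere, lemma~\ref{sub} shows that the upper limit of $\int|u_{W_i}\circ g_k|\,dA$ over each unit disc is bounded by a fixed constant. The same holds for $\psi_k$ by lemma~\ref{compact}. By (\ref{parts}), these terms contribute $O(R^{-2})$. \BOX

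\section{Implication for entire curves and algebraic curves}

It remains to compare proposition~\ref{local} with the total mass of $\nu$, first on a disc and then on a compact curve.

\begin{prop}\label{kob}
$X$ is Kobayashi hyperbolic modulo $E$.
\end{prop}

\pf Let $f:\DD\to X$ be centered in a fixed compact subset of $X\setminus E$. Lift $h=a\circ f$ to $\CC^{n-1}$. Put $G_r=\log^+(r^2/|z|^2)$ and
$$T(r)=\int G_r\,h^*\omega_A=\frac1{2\pi}\int_0^{2\pi}|h(re^{i\vartheta})-h(0)|^2d\vartheta.$$
It suffices to bound $T(1/2)$. Indeed, $h$ then maps a disc of fixed radius into one of finitely many small balls in $A\setminus\Delta$, over which $X$ is hyperbolic.

Suppose that $T(1/2)\to\infty$ along a sequence of discs. By Borel's growth lemma, there is $r\in[1/2,3/4]$ such that $T=T(r)$ and $\delta=T^{-1/100}$ satisfy $T(r+2\delta)\le2T$. By Cauchy's estimates, for large $T$,
\begin{equation}\label{cauchy}
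|h'|\le T^{0.52},\qquad|h''|\le T^{0.53}\qquad\text{for }|z|\le r+\delta/2.
\end{equation}
Write $G=G_r$. By lemma~\ref{height}(b) we have $U\le C\log T$ on $|z|=r$, and by lemma~\ref{height}(c) we have $U(0)\geq-C$. Jensen's formula gives
\begin{equation}\label{upper}
\int G\,d\nu\le C_1T+C\log T.
\end{equation}

Let $Z$ be the set of points with $T^{-1/4}\le|z|\le r-T^{-1/4}$ and $|h'(z)|\geq T^{0.4}$. By (\ref{cauchy}), the integral of $G\,h^*\omega_A$ outside $Z$ is $O(T^{0.8})$. For $z\in Z$ and $|z'-z|\le T^{-1/3}$ we have, uniformly,
\begin{equation}\label{slow}
|h'(z')-h'(z)|=o(|h'(z)|),\qquad G(z')=(1+o(1))\,G(z).
\end{equation}
So, for any choice of points $z\in Z$ along our sequence, the maps $w\mapsto f(z+w/|h'(z)|)$ have a straightening subsequence. Put $\varrho(z)=R_0/|h'(z)|$. For large $T$ and all $z\in Z$, proposition~\ref{local} gives
$$\varrho(z)^{-2}\int\chi\Big(\frac{z'-z}{\varrho(z)}\Big)d\nu(z')\geq\Big(C_1+\frac c2\Big)|h'(z)|^2.$$
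Multiply by $G(z)\,dA(z)$ and integrate over $Z$. By (\ref{slow}), the weight that the left side then gives to $d\nu(z')$ is at most $(1+o(1))G(z')$. Hence
$$\int G\,d\nu\geq\Big(C_1+\frac c2-o(1)\Big)T,$$
which contradicts (\ref{upper}). \BOX

\begin{prop}\label{alg}
$X$ is algebraically hyperbolic modulo $E$.
\end{prop}

\pf Let $f:S\to X$ be nonconstant, with $S$ compact of genus $g$ and $f(S)\not\subset E$. If $h=a\circ f$ is constant, then $f$ covers a smooth fiber and we use Hurwitz's formula. Otherwise $g\geq1$ and $h$ meets $\Delta$, so lemma~\ref{height} applies. Put $d=\int h^*\omega_A$. Since $e^{\psi/M}|dz|^2$ is a conformal metric, $\int dd^c\psi=M(2g-2)$. Thus
\begin{equation}\label{total}
\int f^*\omega\le Cd+M(2g-2),\qquad\int d\nu=C_1d+BM(2g-2).
\end{equation}
It suffices to exclude a sequence of curves with $(2g-2)/d\to0$.

Fix a small $\epsilon>0$. By averaging over the unit sphere, we find an invariant $1$-form $\eta$ of norm one on $A$ such that the set where $|h^*\eta|<\epsilon|dh|$ has $h^*\omega_A$-area at most $n\epsilon^2d$. The form $h^*\eta$ defines a flat metric on $S$ with $2g-2$ zeros, counted with multiplicity. The points within distance $\rho$ of a zero have flat area at most $2\rho^2(2g-2)$. Every other point $z$ is the center of an immersed disc $\iota_z:D(0,\rho)\to S$ with $\iota_z^*h^*\eta=dw$.

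For fixed $w$, the map $z\mapsto\iota_z(w)$ is injective and preserves the flat area. So, for a positive measure $m$ on $S$ and a function $\beta\geq0$ on $D(0,\rho)$,
\begin{equation}\label{fubini}
\int_z\Big(\int\beta\,d(\iota_z^*m)\Big)dA(z)\le m(S)\int\beta\,dA,
\end{equation}
where $dA(z)$ is the flat area.

The Gauss map $\gamma:S\to\PP({\rm Lie}\,A)$ of $h$ has degree at most $2g-2$. Let $\rho\to\infty$ slowly along the sequ ence, and apply (\ref{fubini}) to $m=\gamma^*\omega_{FS}$. Outside a set of flat area $o(d)$, the area of $\gamma\circ\iota_z$ tends to zero uniformly. Hence $\gamma\circ\iota_z$ is asymptotically constant on $D(0,\rho/2)$. Let $Z$ be the set of these points $z$ at which, in addition, $\tau(z)=|dh|/|h^*\eta|$ is at most $1/\epsilon$. Note that $\tau\geq1$, and that
$$\int_Zh^*\omega_A=\int_Z\tau^2dA\geq(1-n\epsilon^2-o(1))\,d.$$

Take any sequence of points of $Z$, and pass to a subsequence along which $\tau(z)\to\tau$. The maps $w\mapsto f(\iota_z(w/\tau))$ then have a straightening subsequence. Proposition~\ref{local}, with $R=\tau R_0$, shows that eventually
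$$\av{\iota_z^*\nu}{R_0}\geq\Big(C_1+\frac c2\Big)\tau(z)^2\quad\text{for all }z\in Z.$$
Integrating over $Z$ and using (\ref{fubini}), we get
$$\int d\nu\geq\Big(C_1+\frac c2\Big)(1-n\epsilon^2-o(1))\,d.$$
For small $\epsilon$ this contradicts (\ref{total}). \BOX\\

Propositions~\ref{kob} and~\ref{alg} prove theorem~\ref{main}.\\

\noindent{\bf Proof of corollary~\ref{cor}:}
By \cite[Proposition 4.5]{LW}, the Albanese map $a:X\to A$ is a base special fibration. Its general fiber is a point or a curve. If it is a point or has genus at most one, it is special, and then so is $X$ by \cite[Theorem 2.8]{LW}.

Suppose that the genus is at least two. Then $\kappa(X)\geq1$ by Viehweg's additivity theorem for fibrations in curves \cite{Vi}, and $\kappa(X)<\dim X$ by theorem~\ref{main}. A very general fiber $F$ of the Iitaka fibration has positive dimension and $\kappa(F)=0$, so it is not contracted by $a$. By Kawamata's theorems \cite{Ka}, its image is a translate of an abelian subvariety, hence all of $A$, and $F$ is birational to an \'etale cover of $A$.

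There are only countably many such covers. So after an \'etale base change there is a curve $\Gamma$ with a dominant rational map $\Gamma\times A\dashrightarrow X$ over $A$. By the theorem of de Franchis and Severi, the general fibers of $a$ all define the same subfield of $\CC(\Gamma)$. Thus this \'etale cover of $X$ is birational to the product of $A$ and a curve of genus at least two. The entire curve lifts to the cover, and it cannot be Zariski dense there. This contradiction completes the proof. \BOX

\end{document}
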